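\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}\newcommand{\by}{\mathbf y}\newcommand{\bz}{\mathbf z}
\newcommand{\hk}{\mathsf p}\newcommand{\Q}{\mathsf Q}\newcommand{\A}{\mathsf A}
\newcommand{\cL}{\mathcal L}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
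\newcommand{\br}[1]{\langle #1\rangle}

\title[Local CLT and KPZ equation]{The range of the local central limit theorem and the KPZ equation for the Random Conductance Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how far from the diagonal the quenched local central limit theorem holds for random walks among i.i.d.\ uniformly elliptic conductances on $\Z^d$. For $|x|=o(t)$ we find the exact asymptotics of the averaged heat kernel. The quenched kernel $p_t(0,x)$ is asymptotic to it, in probability, if and only if $|x|\ll t^{5/6}$ when $d=2$, if and only if $|x|\ll t/(\log t)^{1/3}$ when $d=3$, and always when $d\ge4$. In the plane, at distances of order $t^{5/6}$, the centered logarithm of the heat kernel converges to the solution of the KPZ equation. The law of the conductances is fixed and its contrast is arbitrary.

\smallskip\noindent
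\textbf{Keywords}: random conductances, heat kernel, local limit theorem, moderate deviations, KPZ equation.
\end{abstract}
\maketitle

\section{Introduction and Results}

This paper is about the heat kernel $p_t(0,x)$ of the Random Conductance Model (RCM) at distances much larger than $\sqrt t$. For a sum of independent steps, the local central limit theorem remains true up to $|x|=o(t)$, once the Gaussian exponent is replaced by the Cram\'er rate function \cite{R}. We ask how far the same is true for the RCM, and what happens when it stops being true.

The answer has two parts. The first subsection concerns the averaged kernel, which behaves like that of a sum of independent steps in every dimension. The second concerns the quenched kernel, which does not. It contains the main results and the discussion of earlier work.

Notation: $c$ and $C$ are positive constants that may change from line to line, and $\|\cdot\|_p$ is the norm of $L^p(\PP)$.

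\subsection{Part I: The model and the averaged kernel}
Let $d\ge2$. Attach conductances $\omega_e$ to the nearest-neighbor edges of $\Z^d$, and assume throughout that for some $\kappa>0$,
\begin{equation}\tag{E}\label{E}
\text{the $\omega_e$ are i.i.d.\ under $\PP$, take values in $[\kappa,\kappa^{-1}]$, and are not a.s.\ constant.}
\end{equation}
The variable speed random walk $X$ has generator $\cL f(x)=\sum_{y\sim x}\omega_{xy}(f(y)-f(x))$ and heat kernel $p_t(x,y)=P^x_\omega(X_t=y)$. Its diffusion matrix is a multiple of the identity. We multiply the conductances by a constant so that it equals the identity; this only changes the unit of time. Put $k_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$. The quenched local central limit theorem \cite{BH,BD} states that
\begin{equation}\label{lclt}
\lim_{t\to\infty}\ \sup_x\ t^{d/2}|p_t(0,x)-k_t(x)|=0\qquad\PP\text{-a.s.}
\end{equation}

\begin{theorem}\label{thA}
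There is $r_0>0$ such that the limit
$\Lambda(\lambda)=\lim_{t\to\infty}t^{-1}\log\E E^0_\omega e^{\lambda\cdot X_t}$
exists for $|\lambda|<r_0$. It is analytic for $\lambda\ne0$, and $\Lambda(\lambda)\sim|\lambda|^2/2$ as $\lambda\to0$. Let $I(\cdot)$ be the Legendre transform of $\Lambda$ on this ball. Then
\[
\E\, p_t(0,x)=(1+o(1))\,(2\pi t)^{-d/2}e^{-tI(x/t)}\qquad\text{as }t\to\infty,\ x/t\to0 .
\]
\end{theorem}

\subsection{Part II: The quenched kernel}
Under \eqref{E}, Delmotte \cite{D} proved Gaussian upper and lower bounds on $p_t(0,x)$ for $|x|\le t$. The two bounds have different constants in the exponent. Large deviation principles, as in \cite{V}, describe the leading exponential order when $|x|\asymp t$. The kernel itself is identified by \eqref{lclt}, but only for $|x|=O(\sqrt t)$.

Much work has gone into finding how degenerate the conductances may be in \eqref{lclt}. Boukhadra, Kumagai and Mathieu \cite{BKM} found the critical exponents for i.i.d.\ conductances with a polynomial lower tail. For ergodic conductances see \cite{ADS,BS}, and \cite{ACSY} for recent on-diagonal bounds. Much less is known about how large $x$ may be. The nearly optimal error estimate of Dario and Gu \cite{DG} gives $p_t(0,x)\sim k_t(x)$ for $|x|\le c\sqrt{t\log t}$.

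We study the ratio
\[
Y_t(x)=\frac{p_t(0,x)}{\E\,p_t(0,x)} .
\]
By Theorem \ref{thA}, the convergence $Y_t(x)\to1$ is the quenched local limit theorem in Cram\'er's form.

\begin{theorem}[Range of the local limit theorem]\label{thB}\

\noindent$(1)$ Let $t\to\infty$ and $x=x(t)=o(t)$. If $d\ge4$, then $Y_t(x)\to1$ in probability. If $d=2$ or $3$, this convergence holds if and only if
\[
|x|=o(t^{5/6})\quad(d=2),\qquad\qquad |x|=o\big(t/(\log t)^{1/3}\big)\quad(d=3).
\]
$(2)$ Let $b<5/6$ if $d=2$, and $b<1$ if $d\ge3$. Then $\sup_{|x|\le t^b}|Y_t(x)-1|\to0$, $\PP$-a.s.
\end{theorem}

To describe the transition in the plane we need a constant. For a unit vector $\ell$, let $\Psi$ be the harmonic coordinate in direction $\ell$, see \cite{SS}. It satisfies $\cL\Psi=0$, it is linear in $\ell$, its gradient is stationary with mean $\ell$, and
\begin{equation}\label{sublin}
\max_{|y|\le R}|\Psi(y)-\ell\cdot y|=o(R)\qquad\PP\text{-a.s.}
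\end{equation}
Identify the edge $e=\{y,y+\mathbf e_i\}$ with $(y,i)$, write $\nabla_e\Psi=\Psi(y+\mathbf e_i)-\Psi(y)$, and let $\le$ be the lexicographic order on edges. Let $\omega^e$ be $\omega$ with $\omega_e$ replaced by an independent copy $\omega'_e$. Set
\begin{equation}\label{sigma}
D_e=(\omega_e-\omega_e')\nabla_e\Psi(\omega)\nabla_e\Psi(\omega^e),\qquad
\xi_e=\E[D_e\mid\omega_b,\ b\le e],\qquad
\sigma(\ell)^2=\sum_{i=1}^d\E\,\xi_{(0,i)}^2 .
\end{equation}
We shall see that $\sigma$ is finite, continuous and strictly positive.

Let $\cW$ be a space-time white noise, and let $\cZ$ be the It\^o solution of the one-dimensional stochastic heat equation
\[
\partial_\rho\cZ=\tfrac12\partial_\beta^2\cZ+\cZ\,\cW,\qquad \cZ(0,\cdot)=\delta_0 .
\]
Then $\log\cZ$ is the narrow wedge solution of the KPZ equation \cite{ACQ}. Put $\cY=\cZ/\E\cZ$.

\begin{theorem}[KPZ equation]\label{thC}
Let $d=2$, $t\to\infty$ and $x=x(t)$.

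\noindent$(1)$ Suppose that $x/|x|\to\ell$ and $\sigma(\ell)^4|x|^6/t^5\to T\in(0,\infty)$. Then $Y_t(x)$ converges in law to $\cY(T,0)=\sqrt{2\pi T}\,\cZ(T,0)$. More generally, in the sense of finite-dimensional distributions,
\[
\Big(Y_{\rho t}\big([\rho x+\beta\sqrt t\,\ell^\perp]\big)\Big)_{\rho>0,\,\beta\in\R}\ \Longrightarrow\ \Big(\cY(\rho T,\beta\sqrt T)\Big)_{\rho>0,\,\beta\in\R},
\]
where $\ell^\perp$ is a unit vector orthogonal to $\ell$ and $[\,\cdot\,]$ is the integer part.

\noindent$(2)$ If $|x|/t^{5/6}\to\infty$ and $x=o(t)$, then $Y_t(x)\to0$ in probability.
\end{theorem}

\begin{corollary}\label{corTW}
Let $d=2$ and $T=\sigma(x/|x|)^4|x|^6/t^5$. If $T\to\infty$ sufficiently slowly as $t\to\infty$, then
\[
(T/2)^{-1/3}\big(\log p_t(0,x)+\log(2\pi t)+tI(x/t)+T/24\big)
\]
converges in law to the GUE Tracy--Widom distribution.
\end{corollary}

\begin{remarks}
$(1)$ The exponents can be guessed as follows. Let $\eps=|x|/t$. In blocks of side $1/\eps$, the walk conditioned to reach $x$ is a directed path of $N=\eps^2t$ steps. The conductivity of a block fluctuates by about $\eps^{d/2}$. So the path resembles a directed polymer with $d-1$ transverse dimensions at inverse temperature $\eps^{d/2}$. Such a polymer feels the disorder when $\eps^2\sqrt N\asymp1$ if $d=2$ \cite{AKQ}, and when $\eps^3\log N\asymp1$ if $d=3$ \cite{CSZ}.

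$(2)$ KPZ fluctuations are known for one-dimensional walks whose environment is resampled at every time step \cite{BC,CG,DDP}; see \cite{LT} for the physical prediction. For static environments, the analogy with polymers has been used to compare quenched and averaged exponential rates \cite{IV,YZ}. We know of no earlier KPZ limit for a walk in a static environment.

$(3)$ The proof of Theorem \ref{thA} uses the spectral method of Nagaev and Guivarc'h \cite{HH}, on a space adapted to the problem. The variables $\xi_e$ are the martingale differences used by Biskup, Salvi and Wolff \cite{BSW} for the effective conductance. Estimating variances by the sensitivity to single conductances goes back to Naddaf and Spencer \cite{NS}.

$(4)$ Uniform ellipticity is used throughout, so the polynomial lower tails of \cite{BKM} are not covered. We also do not identify the limit law at the threshold for $d=3$. In view of \cite{CSZ}, we expect it to be log-normal below a critical constant.
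\end{remarks}

Sections \ref{s2} and \ref{s3} prove the results of Parts I and II. Section \ref{s3} rests on Propositions \ref{pM} and \ref{pL}. These are proved in Section \ref{s6}, after the gradient estimates of Section \ref{s4} and the decoupling estimates of Section \ref{s5}. Two routine lemmas are proved in the Appendix.

\section{Proof of the results in Part I}\label{s2}

\subsection{Rescaling and classical estimates}
Fix $\lambda=\eps\ell$ with $|\ell|=1$ and $\eps>0$ small. All constants and limits are uniform in $\ell$. From now on we work on $\eps\Z^d$, with $\int dy=\eps^d\sum_y$ and with the kernel
\[
\hk_t(y,z)=\eps^{-d}p_{t/\eps^2}(y/\eps,z/\eps).
\]
We keep the names $X$ and $\cL$ for the rescaled walk and its generator, and $\nabla_e$ is now the difference quotient. Thus $-\int\phi\,\cL\psi=\eps^d\sum_e\omega_e\nabla_e\phi\nabla_e\psi$. Lattice functions are evaluated at other points by rounding.

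The edge $e=\{y_e,y_e+\eps\mathbf e_i\}$ is regarded as located at $y_e$. The \emph{level} of a point $y$ is $\ell\cdot y$, and $\cF_r$ is generated by the conductances of level at most $r$. We write $\bx=(t,x)$ and $\by=(s,y)$ for space-time points, and $\cC(\by,R)=[s-R,s+R]\times B(y,R)$.

The next two estimates are classical \cite{CKS,D}. They hold for every $\omega$ with values in $[\kappa,\kappa^{-1}]$. For $0\le K\le1/\eps$,
\begin{equation}\label{gauss}
\hk_t(y,z)\le \frac{Ce^{-K|y-z|+CK^2t}}{(t+\eps^2)^{d/2}},\qquad
P^y_\omega\Big(\sup_{s\le t}|X_s-y|\ge R\Big)\le Ce^{-KR+CK^2t}.
\end{equation}
If $(\pm\partial_s+\mu-\cL)\psi=F$ on $\cC(\by,2R)$ with $0\le\mu\le1$, then, for a fixed $\alpha\in(0,1)$,
\begin{equation}\label{moser}
\|\psi\|_{C^\alpha}+\|\cL\psi\|_{L^\infty}+\|\nabla\psi\|_{L^2}\le C_R\big(\|\psi\|_{L^1}+\|F\|_{L^\infty}+\|\partial_sF\|_{L^\infty}\big).
\end{equation}
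The norms are over $\cC(\by,R)$ on the left and over $\cC(\by,2R)$ on the right. This is the De Giorgi--Nash--Moser estimate with Caccioppoli's inequality, applied to $\psi$ and $\partial_s\psi$. By \eqref{lclt} and \eqref{gauss}, for all fixed $K$ and $S$,
\begin{equation}\label{lclt2}
\sup_{1\le t\le S}\ \sup_y\ e^{K|y|}|\hk_t(0,y)-k_t(y)|\longrightarrow0\quad\text{a.s.\ and boundedly, as }\eps\to0 .
\end{equation}
The following lemma is proved in the Appendix.

\begin{lemma}\label{lConc}
Let $1\le t\le2$.

\noindent{\rm(i)} Changing $\omega$ outside $B(0,R)$ changes $\hk_t(0,y)$ by at most $C_Ke^{-K(R+|y|)}$, for every fixed $K$.

\noindent{\rm(ii)} Freeze any set of conductances at any values in $[\kappa,\kappa^{-1}]$. The variance of $\hk_t(0,y)$ with respect to the other conductances is at most $C\eps^\alpha$.
\end{lemma}

\subsection{A transfer operator}
Let $\tau_y$ be the shift of the environment. For $\zeta\in\mathbb C^d$ and a continuous function $F$ of $\omega$, put
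\[
\Q^\zeta_tF=\int\hk_t(0,y)\,e^{\zeta\cdot y}\,F\circ\tau_y\,dy .
\]
This is a semigroup. When $\operatorname{Re}\zeta$ is near $\ell$, the tilt pushes the walk towards higher levels, where the environment is fresh. We choose a norm that turns this into a spectral gap.

Let $F_r$ be obtained from $F$ by integrating out the conductances of level $>r$. It is an everywhere defined version of $\E[F|\cF_r]$. Let $\osc_rF$ be the largest change of $F$ under changes of the conductances of level $\le r$. For small constants $a,\delta,\delta'$ chosen below, set
\begin{gather*}
m_0(r)=e^r+\delta e^{ar},\qquad m_1(r,r')=e^{ar}(e^{r'}+\delta),\\
[F]_0=\sup_{r,\omega}\frac{|F_r-\E F|}{m_0(r)},\qquad[F]_1=\sup_{r\le r'}\frac{\osc_rF_{r'}}{m_1(r,r')},\qquad\|F\|=|\E F|+[F]_0+\delta'[F]_1 .
\end{gather*}
Let $\mathcal B$ be the completion of the space of continuous $F$ with finite norm. Note that
\begin{equation}\label{em}
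|F_m|\le2e^m\|F\|,\qquad m\ge0 .
\end{equation}

\begin{lemma}\label{lQ}
There are $a,\delta,\delta',c_0,c_1>0$ with the following properties. Let $t\ge1$ and $\zeta=\ell+\eta+i\theta$, with $\eta$ real, $|\eta|\le c_0$ and $\theta\in[-\pi/\eps,\pi/\eps]^d$.

\noindent{\rm(i)} For $|\theta|\le c_1$ there is an analytic function $\Lambda_\eps(\zeta)$ such that $\Lambda_\eps(\zeta)-\zeta\cdot\zeta/2\to0$ as $\eps\to0$, uniformly and with all derivatives. Moreover $\|\Q_t^\zeta1\|\le C|e^{t\Lambda_\eps(\zeta)}|$, and for each fixed $m\ge0$,
\begin{equation}\label{eig}
\lim_{\eps\to0}\ \sup_{t\ge1,\,\zeta}\ \E\big|e^{-t\Lambda_\eps(\zeta)}(\Q_t^\zeta1)_m-1\big|=0 .
\end{equation}
{\rm(ii)} For $|\theta|\ge c_1$ we have $\|\Q^\zeta_t1\|\le Ce^{(1/2-4c_0)t}$.
\end{lemma}

\begin{proof}
\emph{Step 1: covariances.} Let $\E F=0$. Fix $y$ and write $l=\ell\cdot y$, $P=\hk_1(0,y)$ and $G=F\circ\tau_y$. Then
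\[
|G_r|\le m_0(r-l)[F]_0,\qquad \osc_rG_{r'}\le m_1(r-l,r'-l)[F]_1 .
\]
Expanding $P$ into martingale increments gives
\[
(PG)_{r'}=P_{r'}G_{r'}+S(r'),\qquad S(r')=\sum_{j\in r'+\{1,2,\dots\}}\big((P_j-P_{j-1})G_j\big)_{r'} .
\]
With $r_-=\max(-r,0)$, Lemma \ref{lConc} provides three bounds:
\[
|P_j-P_{j-1}|\le C_Ke^{-K(|j|+|y|)},\quad \osc_rP_j\le C_Ke^{-K(r_-+|y|)},\quad \big(|P_j-P_{j-1}|\big)_{r'}\le C\eps^{\alpha/2}.
\]
Take their geometric means, with $K$ large, and sum over $j$. For $r\le r'$ we obtain
\begin{equation}\label{cov1}
|S(r')|+e^{-ar}\osc_rS(r')\le C\eps^{\alpha/6}e^{-5|y|}\|F\| .
\end{equation}
Since $\E G_r=0$, we obtain in the same way
\begin{equation}\label{cov2}
|\E[P_rG_r]|=|\E[(P_r-\E P)G_r]|\le C\eps^{\alpha/6}e^{-5|y|}m_0(r)\|F\| .
\end{equation}

\emph{Step 2: contraction on centered functions.} Put $\varrho_0=e^{(1-a)^2/2}$. By \eqref{gauss}, \eqref{lclt2} and $|P_r-\E P|\le\osc_rP$,
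\[
\int P_r\,dy=1,\qquad\int P_re^{-al}dy\le1+Ca,\qquad\int P_re^{(1-a)l}dy\le\varrho_0+o(1)+C\min(1,e^r),
\]
where $C$ does not depend on $a\in(0,1)$. Choose $a$ and $\delta$ so that $1+Ca+C\delta\le\varrho_0$. Then
\begin{align*}
\int P_r\,e^l\,m_0(r-l)\,dy&\le(\varrho_0+o(1))\,m_0(r),\\
\int P_{r'}\,e^l\,m_1(r-l,r'-l)\,dy&\le(\varrho_0+o(1))\,m_1(r,r').
\end{align*}
We also have $\osc_rP_{r'}\cdot\sup|G_{r'}|\le Ce^{-5|y|}m_1(r,r')[F]_0$ and $|S(r)-\E S(r)|\le\osc_rS(r)$. Combine these bounds with \eqref{cov1} and \eqref{cov2}. For $\eta=0$, any $\theta$ and $\Q=\Q_1^\zeta$, we get
\[
|\E\Q F|=o(1)\|F\|,\qquad[\Q F]_0\le\varrho_0[F]_0+o(1)\|F\|,\qquad[\Q F]_1\le\varrho_0[F]_1+C_1[F]_0+o(1)\|F\| .
\]
Choose $\delta'$ and $\varrho_1$ with $\varrho_0+C_1\delta'<\varrho_1<e^{1/2}$. A nonzero $\eta$ inserts a factor $e^{|\eta||y|}$ in the integrals, which adds $C|\eta|\,\|F\|$ to the last two bounds. Finally, Lemma \ref{lConc}(i) gives $\|\Q^\zeta_s1\|\le C$ for $1\le s\le2$, and \eqref{lclt2} gives $\E\Q1=e^{\zeta\cdot\zeta/2}+o(1)$ uniformly in $\zeta$.

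\emph{Step 3: the spectrum.} Split $\mathcal B$ into constants and centered elements. For small $\eta$, we have shown that $\Q$ is within $o(1)$ of a uniformly bounded triangular operator. Its diagonal blocks are the number $e^{\zeta\cdot\zeta/2}$ and an operator of norm at most $\varrho_1$. Hence, for small $\eps$, the resolvent of $\Q$ is uniformly bounded at any fixed distance from $\{|z|\le\varrho_1\}\cup\{e^{\zeta\cdot\zeta/2}\}$.

Take $c_1$ small and then $c_0\ll c_1^2$. Write $\Q_t^\zeta1=\Q^n\Q_s^\zeta1$ with $1\le s\le2$. Cauchy's formula for $\Q^n$ gives (ii).

For $|\theta|\le2c_1$ and $|\eta|\le2c_0$, the point $e^{\zeta\cdot\zeta/2}$ is separated from the disc. So $\Q$ has a simple eigenvalue $e^{\Lambda_\eps(\zeta)}=e^{\zeta\cdot\zeta/2}+o(1)$, analytic in $\zeta$. Its spectral projection $\Pi$ is bounded and satisfies $\|e^{-n\Lambda_\eps}\Q^n-\Pi\|\le Ce^{-cn}$. This proves (i) except for \eqref{eig}. It also shows that
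\[
\|e^{-t\Lambda_\eps}\Q_t^\zeta1-e^{-t'\Lambda_\eps}\Q_{t'}^\zeta1\|\le Ce^{-ct'}\qquad\text{if }t'\ge1,\ t-t'\in\mathbb N .
\]
By \eqref{em}, it therefore suffices to prove \eqref{eig} for bounded $t$. There it follows from \eqref{lclt2}.
\end{proof}

By \eqref{eig}, the limit in Theorem \ref{thA} exists and $\Lambda(\eps\zeta)=\eps^2\Lambda_\eps(\zeta)$ for real $\zeta$ near $\ell$. This gives the stated properties of $\Lambda$.

\subsection{The tilted kernel}
Put $\mu=\Lambda_\eps(\ell)=\frac12+o(1)$ and $v=\nabla\Lambda_\eps(\ell)=\ell+o(1)$. Define
\[
q_t(y,z)=e^{\ell\cdot(z-y)-\mu t}\hk_t(y,z)\mathbf 1_{t\ge0},\qquad\bar k(t,x)=k_t(x-vt)\mathbf 1_{t\ge1}.
\]

\begin{proposition}\label{pA}
For $t\ge1$ and $m\ge0$,
\begin{equation}\label{ann}
\E[q_t(0,x)|\cF_m]\le Ce^m\,t^{-d/2}e^{-c|x-vt|/\sqrt t}.
\end{equation}
For fixed $m$, as $\eps\to0$ and $t\to\infty$ in any manner,
\begin{equation}\label{annlim}
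\sup_x\E\big|\E[q_t(0,x)|\cF_m]-\bar k(t,x)\big|=o(t^{-d/2}).
\end{equation}
\end{proposition}

\begin{proof}
Let $g\ge0$ be smooth and compactly supported on $\R^d$, with integral one. Its lattice Fourier transform satisfies $|\hat g(\theta)|\le C(1+|\theta|)^{-d-1}$ on $[-\pi/\eps,\pi/\eps]^d$, and
\[
\int q_t(0,y)e^{\eta\cdot y}g(y-x)\,dy=(2\pi)^{-d}\int\hat g(\theta)e^{-i\theta\cdot x-\mu t}\,\Q_t^{\ell+\eta+i\theta}1\,d\theta .
\]
In case (i) of Lemma \ref{lQ} we have $\operatorname{Re}\Lambda_\eps(\zeta)\le\mu+v\cdot\eta+|\eta|^2-|\theta|^2/4$. By that lemma and \eqref{em}, the conditional expectation of the right side is at most $Ce^mt^{-d/2}e^{t(v\cdot\eta+|\eta|^2)}$. Take $\eta$ of length $c_0/\sqrt t$ in the direction of $x-vt$. This proves \eqref{ann} for local averages of $q$, and then for $q$ itself by \eqref{moser}. For bounded $t$ one uses \eqref{gauss} instead.

Now take $\eta=0$ and substitute $\theta=\theta'/\sqrt t$. By \eqref{eig} and dominated convergence, \eqref{annlim} holds for the average of $q_t(0,\cdot)$ against $g(\cdot-x)$. If $g$ is supported in $B(0,R)$ with $R$ small, then \eqref{moser} and \eqref{ann} show that this average is within $(CR^\alpha+o(1))t^{-d/2}$ of $q_t(0,x)$ in $L^1(\PP)$. Let $R\to0$.
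\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Here and in Section \ref{s3}, we write $(t^\circ,x^\circ)$ for the unscaled variables of the theorems. When $|x^\circ|=O(\sqrt{t^\circ})$, use \eqref{lclt} and \eqref{gauss}. Passing to subsequences, we may therefore assume $|x^\circ|/\sqrt{t^\circ}\to\infty$.

Since $\Lambda(\lambda)\sim|\lambda|^2/2$, the supremum defining $I(x^\circ/t^\circ)$ is attained at a point $\lambda=\eps\ell$ with $\lambda-x^\circ/t^\circ=o(\eps)$. There $\nabla\Lambda(\lambda)=x^\circ/t^\circ$. Thus
\begin{equation}\label{dict}
\eps\sim\frac{|x^\circ|}{t^\circ},\qquad N:=\eps^2t^\circ\to\infty,\qquad\eps x^\circ=vN,\qquad q_N(0,vN)=\eps^{-d}e^{t^\circ I(x^\circ/t^\circ)}p_{t^\circ}(0,x^\circ).
\end{equation}
Now apply \eqref{annlim}.
\end{proof}

We also record that the quenched tilted kernel is locally almost constant.

\begin{lemma}\label{lFlat}
Fix $R$. As $\eps\to0$ and $t\to\infty$, uniformly in $x$,
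\[
t^{d/2}\sup_{|\tau|,|z|,|z'|\le R}|q_{t+\tau}(z,x+z')-q_t(0,x)|\longrightarrow0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
By \eqref{moser} at both endpoints and \eqref{ann}, the H\"older norm of $(\tau,z,z')\mapsto t^{d/2}q_{t+\tau}(z,x+z')$ has bounded mean. So it is enough to treat one triple at a time. The field $q_t(y,x)$ is stationary and has the same law as $q_t(-x,-y)$, so we may take $z=0$. For a large fixed $S$, the difference is at most
\[
\int q_{t-S}(0,y)\,|q_{S+\tau}(y,x+z')-q_S(y,x)|\,dy .
\]
By \eqref{lclt2}, the last two kernels can be replaced by $\bar k(S+\tau,x+z'-y)$ and $\bar k(S,x-y)$. The error is $e^{-|x-y|}$ times a variable that tends to $0$ in probability, and by \eqref{ann} its contribution is negligible. The two Gaussians are at $L^1$ distance $O(S^{-1/2})$, so what remains has mean at most $CS^{-1/2}t^{-d/2}$. Let $S\to\infty$.
\end{proof}

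\section{Proof of the results in Part II}\label{s3}

\subsection{Strategy}
We reveal the conductances in order of increasing level and expand the heat kernel into martingale differences. The difference at an edge $e$ turns out to be, approximately, a product of three factors: the quenched kernel up to $e$, the variable $\xi_e$, and the averaged kernel after $e$. This is the mild form of a stochastic heat equation. The errors are martingale differences too, so it is enough that each be small relative to its own term.

Fix a smooth, compactly supported $f\ge0$ on $\R\times\R^d$ with integral one, and put
\[
u(s,y)=\int f(s',y')\,q_{s-s'}(y',y)\,ds'dy',\qquad Z(\bx)=\int u(\by)f(\by-\bx)\,d\by .
\]
By Proposition \ref{pA} and Lemma \ref{lFlat}, as $\eps\to0$ and $t\to\infty$,
\begin{equation}\label{smear}
\begin{gathered}
\E u(\bx)\text{ and }\E Z(\bx)\text{ equal }\bar k(\bx)+o(t^{-d/2}),\\
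u(\bx)\text{ and }Z(\bx)\text{ equal }q_t(0,x)+o(t^{-d/2})\text{ in probability.}
\end{gathered}
\end{equation}

Order the cubes $\square_z=z+[0,1)^d$, $z\in\Z^d$, by $\ell\cdot z$, breaking ties lexicographically. Order the edges by their cube, and lexicographically inside a cube. Let $\cG_e$ be generated by the edges up to and including $e$, and $\cG_{z-}$ by the cubes before $\square_z$. Set
\[
\Delta_eZ=\E[Z(\omega)-Z(\omega^e)|\cG_e],\qquad\Delta_zZ=\sum_{e\in\square_z}\Delta_eZ,\qquad\hat u(s,z)=\E[u(s,z)|\cG_{z-}].
\]
By the Hoeffding decomposition, $Z-\E Z=\sum_e\Delta_eZ$ is an orthogonal sum. Every finite subfamily is a sequence of martingale differences. So Burkholder's inequality gives $\|\sum_e\Delta_eZ\|_p^2\le C_p\sum_e\|\Delta_eZ\|_p^2$ for $p\ge2$, the sums being over any set of edges.

We measure sizes with the weights
\[
w(t,x)=w_M(t,x)=\br t^{-d/2}\big(1+|x-vt|/\sqrt{\br t}\big)^{-M},\qquad\br t=1+|t|,
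\]
where $M\ge d+1$ is arbitrary. They satisfy $w(\bx+\by)\le C(1+|\by|)^Cw(\bx)$. A quantity that is both $O(w_{2M})$ and $o(\br t^{-d/2})$ is $o(w_M)$; we use this without comment. Integrals in $s$ without stated limits run over $[-C,t+C]$, with $C$ depending on $f$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lS}
For every function $\phi\ge0$,
\[
\int\Big(\int\phi(s)\,w(\by)w(\bx-\by)\,ds\Big)^2dy\le Cw(\bx)^2\int\phi(s)^2\Big(\br s^{-\frac{d-1}2}+\br{t-s}^{-\frac{d-1}2}\Big)ds .
\]
The same holds with $\int dy$ replaced by the sum over $y\in\Z^d$.
\end{lemma}

For $\phi=1$ the last integral is of order $\cR(t)$, where
\[
\begin{array}{lll}
\cR(t)=\br t^{1/2},&N_*=c_*\eps^{-4},&d=2,\\
\cR(t)=\log(1+\br t),\qquad&N_*=\exp(c_*\eps^{-3}),\qquad&d=3,\\
\cR(t)=1,&N_*=\infty,&d\ge4 .
\end{array}
\]
Here $N_*$ is chosen so that $\eps^d\cR(N_*)$ is small when $c_*$ is small. Put
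\[
\A(\by)=\exp\big(\min\{s_+,6(\ell\cdot y)_+\}/N_*\big).
\]
Constants, including $c_*$, may depend on $f$, $M$ and $p$. Each argument uses finitely many choices of these, and we take the smallest $c_*$. The two key estimates are the following.

\begin{proposition}\label{pM}
Let $p\ge2$. If $c_*$ is small enough, then $\|u(\by)\|_p\le C\A(\by)w(\by)$ for all $\by$, and
\[
\|\Delta_eZ(\bx)\|_p\le C\eps^d\int\A(\by)w(\by)w(\bx-\by)\,ds,\qquad\by=(s,y_e).
\]
\end{proposition}

\begin{proposition}\label{pL}
There are centered variables $\Xi_z$, each depending only on the conductances in $\square_z$, whose quadratic Wasserstein distance to $\mathcal N(0,\sigma(\ell)^2)$ tends to $0$ uniformly in $z$. They satisfy, with $\by=(s,z)$,
\[
\Big\|\Delta_zZ(\bx)-\eps^{d/2}\,\Xi_z\!\int\hat u(\by)\bar k(\bx-\by)\,ds\Big\|_2\le\eps^{d/2}\!\int\gamma\big(\eps,s\wedge(t-s)\big)\A(\by)w(\by)w(\bx-\by)\,ds,
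\]
where $\gamma$ is bounded and $\gamma(\eps,s)\to0$ as $\eps\to0$ and $s\to\infty$.
\end{proposition}

Twice we shall sum only over the cubes with $\ell\cdot z\le n$, where $n\to\infty$ and $n=O(N_*)$. On these cubes $\A\le C$. For $s\ge3n$ we have $|z-vs|\ge s/2$, and hence $w_{2M}(\by)\le Cs^{-M/2}w_M(\by)$. By Lemma \ref{lS},
\begin{equation}\label{drop}
\text{for such sums, the times $s\ge3n$ contribute $o(w(\bx))$ in both propositions.}
\end{equation}

\subsection{Proof of Theorem \ref{thC}}
We use the notation \eqref{dict}. Let $\sigma=\sigma(\ell)$ and $L=(\sigma\eps)^{-4}$, so that $N/L\sim\sigma^4|x^\circ|^6/(t^\circ)^5$. Fix $T_1<\infty$.

\emph{Step 1: an approximate equation.} Enlarge the probability space, independently in each cube, to carry a white noise $W$ on $\R^2$ with $\sup_z\|\Xi_z-\sigma W(\square_z)\|_2\to0$. Include the new variables of the earlier cubes in $\cG_{z-}$; this does not change $\hat u$. For a random field $V$ put $\hat V(s,z)=\E[V(s,z)|\cG_{z-}]$ and
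\[
\cK V(\bx)=L^{-1/4}\sum_zW(\square_z)\int_0^t\hat V(s,z)\,\bar k(t-s,x-z)\,ds .
\]
The summands are orthogonal. So if $\|V(\by)\|_2\le\phi(s)w(\by)$, Lemma \ref{lS} gives
\begin{equation}\label{Kb}
\|\cK V(\bx)\|_2^2\le CL^{-1/2}w(\bx)^2\int_0^t\phi(s)^2\big(\br s^{-1/2}+\br{t-s}^{-1/2}\big)ds .
\end{equation}
The errors in Proposition \ref{pL} are orthogonal as well, and $\A\le C$ for $s\le T_1L+C$. Sum them using Lemma \ref{lS}. By \eqref{smear} and Proposition \ref{pM} with $p=4$, we also have $\|u(\bx)-Z(\bx)\|_2=o(w(\bx))$. Therefore
\begin{equation}\label{mild}
\|u(\bx)-\bar k(\bx)-\cK u(\bx)\|_2=o(w(\bx)),\qquad\text{uniformly for }\sqrt L\le t\le T_1L\text{ and all }x.
\end{equation}

\emph{Step 2: another approximate solution.} Define a linear map $\pi$ by $\pi(\rho Lv+\beta\sqrt L\,\ell^\perp)=(\rho,\beta)$. The first coordinate of $\pi y$ is proportional to the level of $y$. The image of $W$ under $\pi$, divided by $(\ell\cdot v)^{1/2}L^{3/4}$, is a standard white noise $\cW$. Let $\cY$ be driven by it, so that
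\begin{equation}\label{she}
\cY(\rho,\beta)=1+\int_0^\rho\!\!\int\cY(\rho',\beta')\,\mathsf B(\rho',\beta')\,\cW(d\rho'd\beta').
\end{equation}
Here $\mathsf B(\rho',\cdot)$ is the density at time $\rho'$ of the Brownian bridge from $(0,0)$ to $(\rho,\beta)$. By the chaos expansion, $\cY$ is continuous in $L^2(\PP)$ and $\|\cY(\rho,\beta)-1\|_2\le C\rho^{1/4}$ for $0<\rho\le2T_1$. For other $\rho$, redefine $\cY=1$. We claim that
\[
U(\by)=\bar k(\by)\,\cY(\pi y)
\]
also satisfies \eqref{mild}.

It suffices to check this along sequences. If $|x-vt|/\sqrt t\to\infty$, each term is $O(w_{2M})=o(w_M)$. Assume then that $|x-vt|=O(\sqrt t)$. If $t/L\to0$, then $\cY(\pi x)\to1$, and $\cK U=o(w)$ by \eqref{Kb}. There remains the case $t/L\to\rho>0$ and $\pi x\to(\rho,\beta)$. We have
\[
\frac{\cK U(\bx)}{\bar k(\bx)}=L^{-1/4}\sum_zW(\square_z)\,\E[\cY(\pi z)|\cG_{z-}]\,J(z),\qquad J(z)=\int_1^{t-1}k_{s(t-s)/t}(z-sx/t)\,ds .
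\]
Consider the step function equal to $\sqrt L\,J(z)$ on $\pi\square_z$, and let $\eta>0$ be small. Its part coming from $\eta L\le s\le t-\eta L$ converges in $L^2(\R^2)$ to $\mathsf B\mathbf 1_{\eta<\rho'<\rho-\eta}$. Indeed, the integration in $s$ removes the Gaussian factor in the direction $v$, and $(v,\ell^\perp)$ is asymptotically orthonormal. By Lemma \ref{lS}, the remaining part has squared norm $O(\sqrt\eta)$. So the step function converges to $\mathsf B$ in $L^2(\R^2)$.

By continuity of $\cY$, we may replace $\E[\cY(\pi z)|\cG_{z-}]$ with $\cY(\pi(z-10v))$. This variable is $\cG_{z-}$-measurable, and it depends only on the noise below all levels of $\square_z$. The sum is then an It\^o integral against $\cW$. The It\^o isometry and \eqref{she} prove the claim.

\emph{Step 3: stability.} For $K>0$ let
\[
D=\limsup_{\eps\to0}\ \sup_{\sqrt L\le t\le T_1L,\ x}e^{-Kt/L}\,\frac{\|u(\bx)-U(\bx)\|_2}{w(\bx)} .
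\]
This is finite by Proposition \ref{pM}. Subtract the two versions of \eqref{mild} and apply \eqref{Kb}. The times $s\le\sqrt L$ contribute $o(1)$, and we get $D^2\le CK^{-1/2}D^2$. Taking $K$ large gives $D=0$.

Hence $u(\bx)/\bar k(\bx)-\cY(\pi x)\to0$ in $L^2(\PP)$ whenever $t\asymp L$ and $|x-vt|=O(\sqrt L)$. By \eqref{smear} and \eqref{annlim}, the same holds in probability for $q_t(0,x)/\E q_t(0,x)$. The tilt cancels in this ratio. The points in the statement become $t=\rho N$ and $x=\rho Nv+\beta\sqrt N\ell^\perp+o(\sqrt N)$, and $N/L\to T$. This proves (1).

\emph{Step 4: beyond the threshold.} Suppose that $N/L\to\infty$. Let $\bx=(N,vN)$ and $n=KL$, with $K$ fixed. The conditional expectation of $Z(\bx)$ given the cubes with $\ell\cdot z\le n$ is
\[
Z_n=\E Z(\bx)+\sum_{\ell\cdot z\le n}\Delta_zZ(\bx).
\]
Apply Proposition \ref{pL} and \eqref{drop}, and replace $u$ by $U$ using Step 3 with $T_1=3K$. Then repeat the computation of Step 2. Now $s(N-s)/N\sim s$, so the bridge density becomes the free one. We find that $Z_n/\E Z(\bx)$ converges in law to
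\[
\mathcal M_K=1+\int_0^K\!\!\int\cZ\,d\cW=\int\cZ(K,\beta)\,d\beta .
\]
By Jensen's inequality, $\limsup\E[(Z/\E Z)\wedge1]\le\E[\mathcal M_K\wedge1]$.

The right side tends to $0$ as $K\to\infty$, by a change of measure as in \cite{L}. Let $G$ be the integral of $\cW$ over $[0,K]\times[-K^{2/3},K^{2/3}]$, normalized to have variance one. Under $\mathcal M_K\,d\PP$, it has the law of a standard Gaussian plus $(2K^{5/3})^{-1/2}$ times the time spent by an independent Brownian motion in this rectangle. That time is $K$ with probability tending to one. Thus
\[
\E[\mathcal M_K\wedge1]\le\PP(G>K^{1/7})+\E[\mathcal M_K;\,G\le K^{1/7}]\longrightarrow0 .
\]
Together with \eqref{smear}, this proves (2).\qed

\begin{proof}[Proof of Corollary \ref{corTW}]
Amir, Corwin and Quastel \cite{ACQ} proved that $(T/2)^{-1/3}(\log\cY(T,0)+T/24)$ converges to the GUE Tracy--Widom law as $T\to\infty$. Theorem \ref{thC}(1) holds along all sequences, so it is uniform in the direction and for $T$ in compact subsets of $(0,\infty)$. Conclude by a diagonal argument and Theorem \ref{thA}.
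\end{proof}

\subsection{Proof of Theorem \ref{thB}}
The range $|x^\circ|=O(\sqrt{t^\circ})$ is covered by \eqref{lclt}. Outside it, use \eqref{dict} and put $\bx=(N,vN)$. In every dimension, the condition in (1) is equivalent to $\eps^d\cR(N)\to0$.

\emph{Sufficiency.} The condition implies $N\le N_*$. By Proposition \ref{pM}, Burkholder's inequality and Lemma \ref{lS},
\begin{equation}\label{conc}
N^{d/2}\|Z(\bx)-\E Z(\bx)\|_p\le C\big(\eps^d\cR(N)\big)^{1/2}.
\end{equation}
Now use \eqref{smear}.

\emph{Necessity.} For $d=2$, apply Theorem \ref{thC} along a subsequence. For $d=3$, suppose that $\eps^3\log N\ge c$ along a subsequence. Take $n=\exp(c'\eps^{-3})$ with $c'>0$ so small that $n\le\min(\sqrt N,N_*)$. Let
\[
V=N^{3/2}\sum_{\ell\cdot z\le n}\Delta_zZ(\bx).
\]
By Proposition \ref{pM}, \eqref{drop} and Lemma \ref{lS}, we have $\|V\|_4\le C$. In the same way, the errors in Proposition \ref{pL} contribute $o(1)$ to $\|V\|_2$.

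If $|z-jv|\le\sqrt j$ for some $j\in[\sqrt n,n/2]$, then independence, Jensen's inequality and \eqref{smear} give
\[
N^{3/2}\Big\|\Xi_z\int\hat u(\by)\bar k(\bx-\by)\,ds\Big\|_2\ge N^{3/2}\|\Xi_z\|_2\int\E u(\by)\,\bar k(\bx-\by)\,ds\ge\frac cj .
\]
Summing squares over these $z$ yields $\|V\|_2^2\ge c\eps^3\log n-o(1)$, which is bounded below. By H\"older's inequality, so is $\|V\|_1$. Since $V$ is a conditional expectation of $N^{3/2}(Z-\E Z)$, the ratio $Z/\E Z$ does not tend to $1$ in $L^1(\PP)$. It is nonnegative with mean one, so it does not tend to $1$ in probability. By \eqref{smear}, neither does $Y$.

\emph{Almost sure convergence.} Consider integers $t^\circ$ and points with $K\sqrt{t^\circ}\le|x^\circ|\le2(t^\circ)^b$, where $K$ is a large constant. Then $\eps^d\cR(N)\le C(t^\circ)^{-c}$. By \eqref{conc} with $p$ large and the Borel--Cantelli lemma, for each fixed $f$ we have $N^{d/2}(Z-\E Z)\to0$ a.s., uniformly in $x^\circ$.

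Let $Z$ correspond to an $f$ supported in a ball of small radius $R$ about the origin. Let $Z'$ correspond to a fixed $f'$ that is positive on $\cC(0,4)$. By \eqref{moser} at both endpoints,
\[
\sup_{|\tau|\le R}|q_{N+\tau}(0,vN)-Z(\bx)|\le(CR^\alpha+o(1))\,Z'(\bx).
\]
Hence the upper limit of $N^{d/2}|q_{N+\tau}(0,vN)-\E q_{N+\tau}(0,vN)|$ is a.s.\ at most $CR^\alpha$, uniformly in $x^\circ$ and $|\tau|\le\eps^2$. This range of $\tau$ covers the non-integer times. By \eqref{annlim}, $N^{d/2}\E q_{N+\tau}(0,vN)\ge c$ if $K$ is large. Letting $R\to0$ proves (2).\qed

\section{Gradient estimates}\label{s4}

We use one result from quantitative homogenization, due to Marahrens and Otto \cite[Theorem 1]{MO}. On the unscaled lattice, let $H_e(z)$ be the gradient at $e$ of the Green function with pole $z$. Under \eqref{E}, for $d\ge2$ and $p<\infty$,
\begin{equation}\label{MO}
\|H_e(z)\|_p\le C_p(1+|z-y_e|)^{1-d},\qquad\|\nabla_bH_e\|_p\le C_p(1+|y_b-y_e|)^{-d}.
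\end{equation}

\begin{lemma}\label{lLip}
Let $\Gamma_{e,R}$ be the smallest number such that, for all functions $\psi$,
\[
|\nabla_e\psi|\le\Gamma_{e,R}\Big(R^{-1}\sup_{B(y_e,R)}|\psi|+R\sup_{B(y_e,R)}|\cL\psi|\Big).
\]
Then $\|\Gamma_{e,R}\|_p\le C_p$ for all $p<\infty$ and $R\ge C\eps$. Moreover, $\nabla_e\Psi$ has moments of all orders.
\end{lemma}

\begin{proof}
The statement is scale invariant, so let $\eps=1$. Take a cutoff $\phi$ equal to $1$ on $B(y_e,R/4)$ and to $0$ outside $B(y_e,R/2)$, with $|\nabla\phi|\le C/R$. Write a bar for the average over the two ends of an edge. Summation by parts gives
\[
\nabla_e\psi=\sum_b\omega_b\nabla_b(\phi\psi)\nabla_bH_e=-\sum_z\phi H_e\,\cL\psi+\sum_b\omega_b\nabla_b\phi\,\big(\bar\psi\,\nabla_bH_e-\bar H_e\nabla_b\psi\big).
\]
Let $S$ be the bracket in the statement. By Caccioppoli's inequality, the $\ell^2$ norm of $\nabla\psi$ on the support $\mathcal A$ of $\nabla\phi$ is at most $CR^{d/2}S$. Therefore
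\[
\Gamma_{e,R}\le C\Big(R^{-1}\sum_{B(y_e,R)}|H_e|+\sum_{\mathcal A}|\nabla H_e|+R^{d/2-1}\Big(\sum_{\mathcal A}\bar H_e^2\Big)^{1/2}\Big),
\]
and \eqref{MO} bounds the moments of each term. By \eqref{sublin}, $|\nabla_e\Psi|\le\liminf_{R\to\infty}\Gamma_{e,R}$. Fatou's lemma gives the last claim.
\end{proof}

The variable $\Gamma_e:=\Gamma_{e,1}$ depends only on the conductances in $B(y_e,2)$. We rescale $\Psi$ to $\eps\Psi(\cdot/\eps)$, which leaves $\nabla_e\Psi$ unchanged.

\begin{lemma}\label{lTwo}
Let $\by=(s,y_e)$ and $\eps\to0$. Let $\psi$ be random solutions of $(\partial_s+\mu-\cL)\psi=0$, or of its time reversal, on $\cC(\by,2)$. Suppose that, for tight random variables $\vartheta$,
\[
\sup_{(\tau,z)\in\cC(\by,2)}\big|\psi(\tau,z)-\vartheta e^{\pm\ell\cdot(z-y_e)}\big|\to0\quad\text{in probability.}
\]
Then $\nabla_e\psi(s)\mp\vartheta\nabla_e\Psi\to0$ in probability.
\end{lemma}

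\begin{proof}
Fix a small $R$, and apply Lemma \ref{lLip} to $\psi(s,\cdot)-\vartheta\mp\vartheta(\Psi-\Psi(y_e))$. By \eqref{sublin}, its supremum on $B(y_e,R)$ is at most $C|\vartheta|R^2+o(1)$ in probability. By \eqref{moser}, its image under $\cL$ is at most $C|\vartheta|+o(1)$. So its gradient at $e$ is at most $\Gamma_{e,R}(C|\vartheta|R+o(1))$. Let $R\to0$.
\end{proof}

We can now construct the noise. For $e\in\square_z$ put
\[
\xi_e^\square=\E[D_e\mid\omega_b:\ b\in\square_z,\ b\le e],\qquad\Xi_z=\eps^{d/2}\sum_{e\in\square_z}\xi_e^\square .
\]
The variable $D_e$ is antisymmetric in $(\omega_e,\omega_e')$. So the $\xi_e^\square$ are martingale differences.

\begin{lemma}\label{lNoise}
The function $\sigma$ is finite, continuous and positive. The laws of the $\Xi_z$ approach $\mathcal N(0,\sigma(\ell)^2)$ as stated in Proposition \ref{pL}. Moreover $\|\E[D_e|\cG_e]-\xi_e^\square\|_4\to0$, uniformly over the edges at distance at least $\sqrt\eps$ from the boundary of their cube.
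\end{lemma}

\begin{proof}
By Lemma \ref{lLip}, $D_e$ has all moments. It is quadratic in $\ell$, so $\sigma$ is finite and continuous.

Let $D_e^R$ be the conditional expectation of $D_e$ given $\omega_e'$ and the conductances within $R$ lattice steps of $e$. Then $D_e^R\to D_e$ in $L^4(\PP)$. If these conductances all lie in the cube of $e$, both $\E[D_e|\cG_e]$ and $\xi_e^\square$ are within $\|D_e-D_e^R\|_4$ of $\xi_e^R=\E[D^R_e\mid\omega_b,\ b\le e]$. This gives the last claim. By orthogonality, it also shows that $\Xi_z$ is close in $L^2(\PP)$ to $\eps^{d/2}\sum_{e\in\square_z}\xi_e^R$, when $R$ is large and then $\eps$ is small. The $\xi_e^R$ are stationary, orthogonal and finitely dependent. The central limit theorem for finitely dependent fields gives the convergence of $\Xi_z$ in law, and the variances converge too.

For positivity, let $\Psi_R$ be harmonic in $B(y_e,R)$ with boundary values $\ell\cdot y$. The resolvent identity gives
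\[
\nabla_e\Psi_R(\omega^e)=\big(1+(\omega_e-\omega_e')\mathsf r\big)\nabla_e\Psi_R(\omega),
\]
where $\mathsf r\in[0,1/\omega_e']$ is an effective resistance across $e$. The factor lies between $1$ and $\omega_e/\omega_e'$, so it is at least $\kappa^2$. By \eqref{sublin}, the maximum principle and Lemma \ref{lLip}, $\nabla_e\Psi_R\to\nabla_e\Psi$ in probability as $R\to\infty$. Thus, for $e=(0,i)$,
\[
\E[\xi_e\omega_e]=\tfrac12\E\big[(\omega_e-\omega_e')^2\nabla_e\Psi(\omega)\nabla_e\Psi(\omega^e)\big]\ge\tfrac12\kappa^2\operatorname{Var}(\omega_e)\,\ell_i^2 .
\]
This is positive for some $i$.
\end{proof}

\section{Decoupling estimates}\label{s5}

Fix $\bx$ and an edge $e$. Put $y=y_e$, $r=\ell\cdot y$ and $\by=(s,y)$. The backward counterpart of $u$ is
\[
h(s,z)=\int q_{t'-s}(z,x')\,f(\bx'-\bx)\,d\bx',\qquad \bx'=(t',x').
\]
The functions $\psi(s,z)=e^{-\ell\cdot(z-y)}u(s,z)$ and $\chi(s,z)=e^{\ell\cdot(z-y)}h(s,z)$ satisfy
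\[
(\partial_s+\mu-\cL)\psi=e^{-\ell\cdot(z-y)}f,\qquad(-\partial_s+\mu-\cL)\chi=e^{\ell\cdot(z-y)}f(\cdot-\bx).
\]
Pair the first equation in the environment $\omega$ with the second in $\omega^e$. This gives the exact formula
\begin{equation}\label{Theta}
\Delta_eZ(\bx)=\eps^d\int\Theta_e(s)\,ds,\qquad\Theta_e(s)=-\E\big[(\omega_e-\omega_e')\,\nabla_e\psi(s;\omega)\,\nabla_e\chi(s;\omega^e)\,\big|\,\cG_e\big].
\end{equation}
We want to bound $\Theta_e$ by the $L^p$ norm of $u$, with the same $p$, and by only the conditional mean of $h$.

Let $\iota$ be the indicator of the $1$-neighborhood of the support of $f$. Define
\[
u^\sharp(s)=\int_{-\infty}^{s+10}e^{-(s-\tau)/3}\int_{B(y,10)}(u+\iota)(\tau,z)\,dz\,d\tau .
\]
Define $h^\sharp(s)$ in the same way from $h+\iota(\cdot-\bx)$, with time reversed. The product $u^\sharp h^\sharp$ vanishes outside $[-C,t+C]$. Put $m_*=20+2d$. By \eqref{ann}, and \eqref{gauss} for short times,
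\begin{equation}\label{hsharp}
\E[h^\sharp(s)|\cF_{r+m}]\le Ce^m\,w(\bx-\by),\qquad m\ge m_* .
\end{equation}
The first lemma separates $u$ and $h$ from the conductances near $e$.

\begin{lemma}\label{lLoc}
If $\omega^1=\omega^2$ outside $B(y,2)$, then
\[
|\nabla_e\psi(s;\omega^1)|\le C\,\Gamma_e(\omega^1)\,u^\sharp(s;\omega^2),\qquad|\nabla_e\chi(s;\omega^1)|\le C\,\Gamma_e(\omega^1)\,h^\sharp(s;\omega^2).
\]
\end{lemma}

\begin{proof}
The difference $\phi=\psi^1-\psi^2$ solves $(\partial_s+\mu-\cL^1)\phi=(\cL^1-\cL^2)\psi^2$ and vanishes for very negative times. Testing with $\phi$ gives
\[
\|\phi(s)\|_{L^2}^2\le C\int_{-\infty}^se^{-2\mu(s-\tau)}\|\nabla\psi^2(\tau)\|^2_{L^2(B(y,3))}\,d\tau .
\]
Apply \eqref{moser} to $\psi^2$ on each unit time interval, and recall that $\mu\ge1/3$. This shows that the $L^1$ norm of $\psi^1$ on $\cC(\by,2)$ is at most $Cu^\sharp(s;\omega^2)$. The term $\iota$ accounts for the source. Now apply \eqref{moser} and Lemma \ref{lLip} to $\psi^1$. The proof for $\chi$ is the same.
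\end{proof}

The second lemma separates $u$ from the higher levels. Let $u^{(m)}$ and $\psi^{(m)}$ be defined like $u$ and $\psi$, but for the walk killed on reaching level $r+m-1$ or higher. They are $\cF_{r+m}$-measurable, and $u^{(m)}\uparrow u$.

\begin{lemma}\label{lEdge}
Let $\A'\ge1$ be a function whose logarithm has Lipschitz constant $o(1)$. Suppose that $\|u\|_p\le\A'w$ up to time $t+C_2$, where $C_2$ is a large enough constant. Then, for $s$ in the range of integration, $m\ge m_*$, $\tau\le s+10$ and $z\in B(y,10)$,
\begin{gather}
\|(u-u^{(m)})(\tau,z)\|_p\le Ce^{-(1+c)m}\A'(\tau,z)w(\tau,z),\label{kill}\\
\|\Theta_e(s)\|_p\le C\A'(\by)w(\by)w(\bx-\by).\label{edge}
\end{gather}
\end{lemma}

\begin{proof}
Let $\varsigma$ be the killing time. The function $\psi-\psi^{(m)}$ solves the homogeneous equation below the killing level and equals $\psi$ elsewhere. Hence
\[
(u-u^{(m)})(\tau,z)=E_\omega^z\big[e^{\ell\cdot(z-X_\varsigma)-\mu\varsigma}u(\tau-\varsigma,X_\varsigma)\big]\le Ce^{-m}E_\omega^z\big[e^{-\mu\varsigma}u(\tau-\varsigma,X_\varsigma)\big].
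\]
By \eqref{gauss} with a small $K$, for every $\omega$,
\[
E_\omega^z\big[e^{-\mu\varsigma};\ j\le\varsigma<j+1,\ X_\varsigma\in\square_{z'}\big]\le Ce^{-c(j+|z'-y|)} .
\]
Only cubes with $|z'-y|\ge m-C$ occur. By \eqref{moser}, the supremum of $u$ on a unit space-time cell has $L^p$ norm at most $C\A'w$, evaluated at that cell. Summing over the cells gives \eqref{kill}.

Let $\tilde\omega$ be $\omega$ with the conductances in $B(y,2)$ resampled independently. By Lemma \ref{lLoc}, the variable inside the conditional expectation in \eqref{Theta} is at most
\[
C\,\Gamma_e(\omega)\Gamma_e(\omega^e)\,(u^\sharp h^\sharp)(s;\tilde\omega)
\]
in absolute value. The factor $\Gamma_e(\omega)\Gamma_e(\omega^e)$ is independent of $\tilde\omega$. Condition on $\omega$ in $B(y,2)$, on $\omega_e'$, and on $\tilde\omega$ up to level $r+m_*$. This $\sigma$-field contains $\cG_e$, so
\[
\|\Theta_e(s)\|_p\le C\,\big\|\E[u^\sharp(s)h^\sharp(s)|\cF_{r+m_*}]\big\|_p .
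\]
Insert $u+\iota=(u^{(m_*)}+\iota)+\sum_{m>m_*}(u^{(m)}-u^{(m-1)})$ in the definition of $u^\sharp$. In the term of index $m$, condition first on $\cF_{r+m}$. By \eqref{hsharp} and \eqref{kill}, this term is at most
\[
Ce^m\,e^{-(1+c)m}\,\A'(\by)w(\by)w(\bx-\by).
\]
Summing over $m$ proves \eqref{edge}.
\end{proof}

\section{Proof of Propositions \ref{pM} and \ref{pL}}\label{s6}

\begin{proof}[Proof of Proposition \ref{pM}]
Let
\[
A(t)=1+\sup_{s\le t,\ y}\frac{\|u(\by)\|_p}{e^{s_+/N_*}w(\by)} .
\]
By \eqref{gauss} and the semigroup property, $A(t)$ is finite and $A(t+1)\le CA(t)$. Apply Lemma \ref{lEdge} with $\A'=A(t+C_2)e^{s_+/N_*}$, then Burkholder's inequality and Lemma \ref{lS}. We have $\E Z\le Cw$ by \eqref{ann}, and
\[
\int e^{-2(t-s)/N_*}\Big(\br s^{-\frac{d-1}2}+\br{t-s}^{-\frac{d-1}2}\Big)ds\le C\cR(N_*).
\]
Therefore
\[
\|Z(\bx)\|_p\le C\Big(1+\big(\eps^d\cR(N_*)\big)^{1/2}A(t)\Big)e^{t_+/N_*}w(\bx).
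\]
By \eqref{moser}, $u(\bx)\le C\int_{\cC(\bx,C)}(Z+\iota)$. Hence
\[
A(t)\le C+C\big(\eps^d\cR(N_*)\big)^{1/2}A(t),
\]
with constants that do not depend on $c_*$ once $\eps$ is small. For small $c_*$ and $\eps$ this gives $\sup_tA(t)\le C$.

If $s\ge6(\ell\cdot y)_+$, then \eqref{gauss} with a small $K$ gives $u(\by)\le Ce^{-c(s+|y|)}\le Cw(\by)$ for every $\omega$, since $\mu\ge1/3$. Thus $\|u\|_p\le C\A w$ everywhere. The second bound now follows from Lemma \ref{lEdge} with $\A'=C\A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pL}]
For $e\in\square_z$ put\[
\Theta_e'(s)=\Theta_e(s)-\xi_e^\square\,\hat u(s,z)\,\bar k(t-s,x-z).
\]
The variables $\eps^d\int\Theta'_e(s)\,ds$ are martingale differences, hence orthogonal. Their sum over the $O(\eps^{-d})$ edges of $\square_z$ is the quantity to be estimated. By \eqref{edge} and Proposition \ref{pM}, for any $M$,
\[
\|\Theta_e'(s)\|_2\le C\A(\by)w(\by)w(\bx-\by).
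\]
This is enough for the edges within distance $\sqrt\eps$ of the boundary of the cube, which form a fraction $O(\sqrt\eps)$. For the other edges, since $M$ is arbitrary, it suffices to prove
\begin{equation}\label{goal}
\|\Theta_e'(s)\|_2=o\big(\A(\by)\,s^{-d/2}(t-s)^{-d/2}\big)
\end{equation}
along every sequence with $\eps\to0$, $s\to\infty$ and $t-s\to\infty$.

From now on, divide $u$ and $\psi$ by $\A(\by)s^{-d/2}$. Divide $h$, $\chi$ and the number $\vartheta=\bar k(t-s,x-z)$ by $(t-s)^{-d/2}$. By Proposition \ref{pM} and \eqref{moser}, local suprema of $u$ near $\by$ are bounded in $L^8(\PP)$. With Lemma \ref{lFlat}, this gives, for each fixed $R$,
\begin{equation}\label{flat4}
\Big\|\sup_{\cC(\by,R)}|u-u(\by)|\Big\|_4\to0 .
\end{equation}

\emph{Step 1: averaging the backward solution.} Fix $m\ge m_*$ and write $\psi-\psi^{(m)}=\sum_{j>m}(\psi^{(j)}-\psi^{(j-1)})$. The gradient at $e$ of the term of index $j$ is $\cF_{r+j}$-measurable. By Lemma \ref{lLip}, \eqref{moser} and \eqref{kill}, its $L^4$ norm is at most $Ce^{-(1+c)j}$. Bound $|\nabla_e\chi(s;\omega^e)|$ by $C\Gamma_e(\omega^e)h^\sharp(s;\omega)$, condition on $\cF_{r+j}$ and $\omega_e'$, and use \eqref{hsharp}. We find that replacing $\psi$ by $\psi^{(m)}$ changes $\Theta_e(s)$ by at most $Ce^{-cm}$ in $L^2(\PP)$.

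After this replacement, we can integrate out the levels above $r+m$. This replaces $\chi$ by $\bar\chi=\E[\chi|\cF_{r+m}]$ without any error.

\emph{Step 2: the two gradients.} The conductances near $y$ are $\cF_{r+m}$-measurable, so $\bar\chi$ still solves the backward equation on $\cC(\by,4)$. By Proposition \ref{pA} and \eqref{moser}, it is bounded there by $Ce^m$, and it satisfies the hypothesis of Lemma \ref{lTwo} with the constant $\vartheta$ and the plus sign. By \eqref{flat4}, $\psi$ satisfies that hypothesis with the constant $u(\by)$ and the minus sign. Lemma \ref{lLip} provides uniform integrability, so
\[
\|\nabla_e\bar\chi(s)-\vartheta\nabla_e\Psi\|_4\to0,\qquad\|\nabla_e\psi^{(m)}(s)+u(\by)\nabla_e\Psi\|_4\le Ce^{-m}+o(1).
\]
Use the first relation in the environment $\omega^e$, which has law $\PP$, and the second in $\omega$. Letting $m\to\infty$ after taking the limit along the sequence, we obtain
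\[
\big\|\Theta_e(s)-\vartheta\,\E[u(\by)D_e|\cG_e]\big\|_2\to0 .
\]

\emph{Step 3: measurability.} By \eqref{flat4}, both $u(\by)$ and $u(s,z)$ are within $o(1)$ of $u(s,y-2m\ell)$ in $L^4(\PP)$. By \eqref{kill} at that point, the latter is within $Ce^{-m}$ of an $\cF_{r-m+1}$-measurable variable. Since $\cF_{r-m+1}\subset\cG_{z-}$ and $m$ is arbitrary, $\|u(\by)-\hat u(s,z)\|_4\to0$.

So we may replace $u(\by)$ by $\hat u(s,z)$ and take it out of the conditional expectation. By Lemma \ref{lNoise}, we may then replace $\E[D_e|\cG_e]$ by $\xi_e^\square$. This proves \eqref{goal}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lConc}]
(i) Take the geometric mean of \eqref{gauss} for the parameters $2K$ and $(s+\eps^2)^{-1/2}$. It gives $\hk_s(z,y)\le C_Ke^{-K|z-y|}$ for $s\le2$ and $|z-y|\ge1$. If $R\le10$ or $|y|\ge R/2$, the claim follows from \eqref{gauss}. Otherwise, only the paths that leave $B(0,R-1)$ are affected by the change. Apply the strong Markov property at the exit time, and use the bound just obtained.

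(ii) By Duhamel's formula, resampling $\omega_e$ changes $\hk_t(0,y)$ by at most
\[
C\eps^d\int_0^t|\nabla_e\hk_s^{\omega}(0,\cdot)|\,|\nabla_e\hk_{t-s}^{\omega^e}(\cdot,y)|\,ds .
\]
For $s\le t/2$, the second factor is at most $C\eps^{\alpha-1}$ by \eqref{moser}. By the spectral theorem and \eqref{gauss}, $\|\nabla\hk_s(0,\cdot)\|_{L^2}\le C(s+\eps^2)^{-1/2-d/4}$. By Minkowski's inequality, the squares of these half-integrals sum over $e$ to at most
\[
C\eps^{d+2\alpha-2}\Big(\int_0^1(s+\eps^2)^{-1/2-d/4}ds\Big)^2\le C\eps^{2\alpha}\log^2(1/\eps).
\]
The half $s\ge t/2$ obeys the same bound in expectation, because $\omega$ and $\omega^e$ are exchangeable. Conclude by the Efron--Stein inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lS}]
Write $w(\bx)=\br t^{(M-d)/2}\mathsf d(\bx)^{-M}$, where $\mathsf d(\bx)=\sqrt{\br t}+|x-vt|$ is subadditive. In the range of integration, $\br s$ and $\br{t-s}$ are at most $C\br t$. Hence $\min\{w(\by),w(\bx-\by)\}\le Cw(\bx)$, and so
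\[
w(\by)w(\bx-\by)\le Cw(\bx)\big(w(\by)+w(\bx-\by)\big).
\]
It remains to prove that
\[
\int\Big(\int\phi(s)w(s,y)\,ds\Big)^2dy\le C\int\phi(s)^2\br s^{-(d-1)/2}ds .
\]
For $|s|\le|s'|$, split the $y$-integral according to whether $|y-vs|\le|v||s-s'|/2$. Since $\int w(s,y)\,dy\le C$, we get
\[
\int w(s,y)w(s',y)\,dy\le C\br{s'}^{-d/2}\big(1+|s-s'|/\sqrt{\br{s'}}\big)^{-M}.
\]
So the integral of this symmetric kernel over all $s'$ is at most $C\br s^{-(d-1)/2}$. Now use $2\phi(s)\phi(s')\le\phi(s)^2+\phi(s')^2$. Sums over $\Z^d$ are comparable to integrals, because $w$ varies by a bounded factor on unit cubes.
\end{proof}

\end{document}
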